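\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^{3}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Invariant measures on slices of limit sets]{On the invariant measures carried by circular slices of Kleinian limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary: 37A17 Secondary: 28A80, 30F40}

\keywords{Kleinian group, geodesic plane, measure classification, conditional measures}

\begin{abstract}
Let $\Gamma$ be a convex cocompact Kleinian group with limit set $\Lambda$. We classify the $\Gamma$-invariant Radon measures on the space of circles which are carried by the circles meeting $\Lambda$ in at least three points. An ergodic such measure either lives on a closed orbit or is a restriction of the M\"obius invariant volume, and the second kind exists exactly when $\dim_{H}\Lambda>1$. This extends Ratner's measure classification to the geodesic planes which meet the interior of the convex core of a convex cocompact acylindrical $3$-manifold of infinite volume.
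\end{abstract}

\maketitle

\section{Introduction}

Let $G=PSL_{2}(\mathbb{C})$, let $H=PSL_{2}(\R)$, and let $\Gamma<G$ be a discrete group with limit set $\Lambda$. The $H$-orbits in $\Gamma\backslash G$ correspond to the geodesic planes in $M=\Gamma\backslash\Hy$, and also to the $\Gamma$-orbits in the space $G/H$ of oriented circles. When $M$ has finite volume, Ratner's theorem \cite{Rat} shows that an ergodic $H$-invariant probability measure is either the Haar measure or is supported on a closed orbit. In this paper $M$ will be convex cocompact, so in general its volume is infinite. A plane then returns to the convex core only in the directions of the slice $C\cap\Lambda$, where $C$ is its boundary circle, and these directions usually form a null set.

Assume first that $M$ is acylindrical. McMullen, Mohammadi and Oh \cite{MMO1,MMO2} proved that a plane meeting the interior of the convex core is closed or dense in that interior (see also \cite{BO}). Their arguments are topological. To our knowledge the corresponding classification of invariant Radon measures has remained open, even when the core has totally geodesic boundary. It is given in Corollary \ref{C3} below.

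For general convex cocompact $M$, the invariant Radon measures are known when $H$ is replaced by a full horospherical group, by the work of Burger, Roblin and Winter \cite{Bu,Ro,Wi}. Mohammadi and Oh proved that the Burger--Roblin measure is ergodic under a one-parameter unipotent group when $\dim_{H}\Lambda>1$ \cite{MO1}, and classified its joinings \cite{MO2}. These last results concern one particular measure. In Theorem \ref{T1} we consider an arbitrary $H$-invariant Radon measure, and assume only that its typical slices $C\cap\Lambda$ have at least three points. Acylindricity is not needed, and the number three cannot be lowered.

Part of our argument resembles the treatment of slices of self-similar sets by Rapaport \cite{Ra}, which builds on work of Kempton \cite{Ke}. There a measure is disintegrated along affine subspaces, and the dynamics moves the point and the direction of the subspace together. Under this dynamics the conditional measures change only by an explicit ratio of densities \cite[Lemma 13]{Ra}, so that recurrence carries information from the unit scale to all scales. We work in the space of circles. That space is a ruled quadric on which $\Gamma$ acts linearly, and its lines are the pencils of mutually tangent circles. We construct a Markov chain with Lipschitz transition probabilities, for which each of the measures to be classified yields a finite stationary measure. A path of the chain selects a pencil, and Lemma \ref{Lcond} is the counterpart of Rapaport's identity.

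The main ingredients have the following origins. The conditional measures are identified by a drift argument of the type introduced by Ratner \cite{Rat}, Benoist and Quint \cite{BQ}, and Eskin and Lindenstrauss \cite{EL}. The choice of two good times in that argument follows Lindenstrauss \cite{Li}. Positivity of the Lyapunov exponent is obtained from Ledrappier's invariance principle \cite{Le} and the mass transport principle (see \cite{AL}). To pass from the pencils to the whole space we use a theorem of De Philippis and Rindler \cite{DR} and the ergodicity theorem of \cite{MO1}.

Section \ref{S2} contains the statements. The conditional measures on pencils are determined in section \ref{S3}, and the classification is deduced in section \ref{S4}.

\section{\label{S2}Statement of the results}

\subsection{Measures on the space of circles}

For $x,y\in\R^{4}$ set $\ip{x}{y}=-x_{0}y_{0}+x_{1}y_{1}+x_{2}y_{2}+x_{3}y_{3}$, and let $|x|$ be the Euclidean norm. We identify $G$ with the identity component of $SO(3,1)$, and $\Hy$ with the orbit of $o=(1,0,0,0)$. The sphere at infinity is
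\[
\Sp=\{\xi\in\R^{4}\::\:\ip{\xi}{\xi}=0,\ \xi_{0}>0,\ |\xi|=1\},
\]
on which $g\in G$ acts by $\xi\mapsto g\xi/|g\xi|$. The space of oriented circles is
\[
\C=\{v\in\R^{4}\::\:\ip{v}{v}=1\}=G/H.
\]
A vector $v\in\C$ stands for the circle $C_{v}=\Sp\cap v^{\perp}$, which bounds the plane $P_{v}=\Hy\cap v^{\perp}$. Let $\LL$ be a $G$-invariant Radon measure on $\C$.

Let $\Gamma<G$ be discrete, torsion-free and non-elementary. We assume it is convex cocompact, that is, it acts cocompactly on the convex hull of its limit set $\Lambda\subset\Sp$. Set $\delta=\dim_{H}\Lambda$ and
\[
\C_{3}=\{v\in\C\::\:C_{v}\cap\Lambda\mbox{ contains at least three points}\},
\]
which is an invariant Borel set. All Radon measures below are finite on every compact subset of $\C$.

\begin{thm}
\label{T1}(i) Let $m\ne0$ be an ergodic $\Gamma$-invariant Radon measure on $\C$ with $m(\C\setminus\C_{3})=0$. Then either $m$ is a multiple of the counting measure on a closed orbit $\Gamma v$, where $v$ has a non-elementary stabilizer, or $m$ is a multiple of $\LL|_{\C_{3}}$.

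(ii) We have $\LL(\C_{3})>0$ if and only if $\delta>1$, and in this case $\LL|_{\C_{3}}$ is ergodic.
\end{thm}

Two consequences of Theorem \ref{T1} are the following.

\begin{cor}
\label{C1}Every $\Gamma$-invariant Radon measure carried by $\C_{3}$ is the sum of a multiple of $\LL|_{\C_{3}}$ and a measure carried by countably many closed orbits. If $\delta\le1$ it is purely atomic.
\end{cor}

\begin{cor}
\label{C2}For $\LL$-a.e. $v\in\C$, the slice $C_{v}\cap\Lambda$ either has at most two points or has Hausdorff dimension $\delta-1$.
\end{cor}

\begin{rem*}
Theorem \ref{T1} fails for slices with two points. If $\Gamma$ is a cocompact Fuchsian group, then every geodesic current defines an invariant Radon measure on the circles orthogonal to $\Lambda$. The planes with fractal closures in \cite{MMO1} arise in the same way.
\end{rem*}

\subsection{Planes in acylindrical manifolds}

Assume that $M=\Gamma\backslash\Hy$ is acylindrical and has infinite volume. Then $\Lambda$ is a Sierpi\'nski carpet (see \cite{MMO2}). Let $F^{*}\subset\Gamma\backslash G$ be the union of the $H$-orbits whose planes meet the interior of the convex core.

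\begin{cor}
\label{C3}An ergodic $H$-invariant Radon measure on $\Gamma\backslash G$ which gives positive mass to $F^{*}$ is either supported on a closed $H$-orbit, or is a multiple of the restriction of the Haar measure to $F^{*}$.
\end{cor}

\begin{rem*}
We do not treat groups with cusps, nor measures which are invariant only under a unipotent subgroup of $H$.
\end{rem*}

\section{\label{S3}The conditional measures on pencils}

\subsection{Preliminaries}

For $g\in G$ the operator norm is $\|g\|=e^{d(o,go)}$, and the singular values are $\|g\|,1,1,\|g\|^{-1}$. By the Cartan decomposition there are $\xi_{g},\xi_{g}^{*}\in\Sp$ with
\begin{equation}
\bigl|\,gx+\|g\|\ip{x}{\xi_{g}}\xi_{g}^{*}\,\bigr|\le|x|\quad\mbox{for each }x\in\R^{4},\label{E1}
\end{equation}
where $\xi_{g}$ is the endpoint of a ray from $o$ through $g^{-1}o$. We shall also use that $|v|\asymp e^{d(o,P_{v})}$ for $v\in\C$, and that
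\begin{equation}
-2\ip{\xi}{\xi'}=|\xi-\xi'|^{2}\quad\mbox{for }\xi,\xi'\in\Sp.\label{E2}
\end{equation}

Fix a finite symmetric generating set $\Sigma$ of $\Gamma$, and set $L=\max_{\gamma\in\Sigma}\log\|\gamma\|$. For $v\in\C$ and $\gamma\in\Sigma$ define
\[
c(v,\gamma)=(|v|\,|\gamma v|)^{-3/2},\qquad\pi(v)=\sum_{\gamma\in\Sigma}c(v,\gamma),\qquad p(v,\gamma)=\frac{c(v,\gamma)}{\pi(v)}.
\]
Then $\pi(v)\asymp|v|^{-3}$ and $p$ is bounded away from $0$. Since $|v|\ge1$ on $\C$, there is $C_{0}>0$ with
\begin{equation}
|\log p(v,\gamma)-\log p(v',\gamma)|\le C_{0}|v-v'|\quad\mbox{for }v,v'\in\C.\label{E3}
\end{equation}

Every invariant Radon measure $m$ carried by $\C_{3}$ satisfies
\begin{equation}
\int\pi\,dm<\infty.\label{E4}
\end{equation}
To see this let $\xi\in C_{v}\cap\Lambda$, and let $x$ be the point of $P_{v}$ nearest to $o$. The triangle $o,x,\xi$ has a right angle at $x$, so $x$ is within distance $1$ of the ray from $o$ to $\xi$. By convex cocompactness there is $\gamma\in\Gamma$ with $d(x,\gamma o)=O(1)$. Hence $|v|\asymp\|\gamma\|$, and $\gamma^{-1}v$ lies in a fixed compact set $Y_{0}\subset\C$. The integral in (\ref{E4}) is therefore at most a constant times $m(Y_{0})\sum_{\gamma\in\Gamma}\|\gamma\|^{-3}$, which is finite.

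For the rest of this section fix a \emph{non-atomic} ergodic invariant Radon measure $m$ carried by $\C_{3}$, normalized so that $\mu=\pi m$ is a probability measure. Consider the Markov chain which moves from $v$ to $\gamma v$ with probability $p(v,\gamma)$. For $a=(a_{1},a_{2},\ldots)\in\Sigma^{\mathbb{N}}$ write $g_{n}=a_{n}\cdots a_{1}$ and $g_{0}=1$. Let $\PP_{v}$ be the law of the sequence of steps of the chain started at $v$, so that the word $a_{1},\ldots,a_{n}$ has probability $\prod_{j\le n}p(g_{j-1}v,a_{j})$. Set
\[
Z=\C\times\Sigma^{\mathbb{N}},\qquad d\nu(v,a)=d\PP_{v}(a)\,d\mu(v),\qquad T(v,a)=(a_{1}v,(a_{2},a_{3},\ldots)).
\]
Since $c(\gamma v,\gamma^{-1})=c(v,\gamma)$ and $m$ is invariant, the chain is reversible with respect to $\mu$. Its invariant sets are the $\Gamma$-invariant sets, so $(Z,\nu,T)$ is measure preserving and ergodic.

The $T$-preimages of $z=(v,a)$ are the points $z_{\gamma}=(\gamma v,(\gamma^{-1},a_{1},a_{2},\ldots))$ with $\gamma\in\Sigma$. Reversibility gives
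\begin{equation}
\int f\,d\nu=\int\sum_{\gamma\in\Sigma}p(v,\gamma)f(z_{\gamma})\,d\nu(z)\quad\mbox{for Borel }f\ge0.\label{E5}
\end{equation}
The \emph{preimage chain} is the chain on $Z$ which moves from $z$ to $z_{\gamma}$ with probability $p(v,\gamma)$. If its steps are $\gamma_{1},\gamma_{2},\ldots$ we write $k_{j}=\gamma_{j}\cdots\gamma_{1}$, and denote its position at time $j$ by $z_{(j)}$. The sequence $(k_{j})$ has the same law as $(g_{j})$ has under $\PP_{v}$.

Let $\ell\ge0$ be the $\nu$-a.e. limit of $\frac{1}{n}\log\|g_{n}\|$.

\subsection{Auxiliary lemmas}

The assumption that the slices have three points is needed for the first lemma.

\begin{lem}
\label{Leq}There is no measurable family $\{\eta_{v}\}$ of probability measures on $\Sp$ with $\eta_{\gamma v}=\gamma\eta_{v}$ for every $\gamma\in\Gamma$ and $m$-a.e. $v$.
\end{lem}

\emph{Proof:} First, there is no measurable equivariant map from $(\C,m)$ to $\Hy$. By ergodicity such a map would take values in a single $\Gamma$-orbit. One of its fibers would then be a set of positive measure with pairwise disjoint translates, and by ergodicity this set would be an atom.

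Assume that the family exists. A probability measure on $\Sp$ with no atom of mass at least $\frac12$ has a conformal barycenter in $\Hy$ \cite{DE}. So by the previous paragraph the set $F_{v}$ of such atoms of $\eta_{v}$ has one or two points for a.e. $v$. Moreover $F_{v}\subset C_{v}\cap\Lambda$. Otherwise we could project the points of $F_{v}\setminus(C_{v}\cap\Lambda)$ to the convex hull of $C_{v}\cap\Lambda$, and take the midpoint of the projections.

For $\xi\in F_{v}$ identify the oriented plane $P_{v}$ with the upper half-plane so that $\xi=\infty$. Let $Q\subset\R$ be the closed set which corresponds to $(C_{v}\cap\Lambda)\setminus\{\xi\}$. It has at least two points, and the vertical lines above it lie in the convex hull of $\Lambda$.

Let $\mathcal{F}$ be a Dirichlet fundamental domain for $\Gamma$. For an equivariant family $\lambda=\{\lambda_{v,\xi}\}$ of measures on these vertical lines set
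\[
\|\lambda\|=\int\sum_{\xi\in F_{v}}\lambda_{v,\xi}(\mathcal{F})\,dm(v).
\]
If $\|\lambda\|=0$ then $\lambda$ vanishes a.e. The number $\|\lambda\|$ does not change when $\lambda$ is pushed forward by an equivariant family of maps. This follows from the invariance of $m$, by splitting $\lambda$ according to the translate of $\mathcal{F}$ which contains the image. Finally $\|\lambda\|<\infty$ if the measures $\lambda_{v,\xi}$ are uniformly bounded on unit balls, since $\mathcal{F}$ meets the convex hull of $\Lambda$ in a bounded set and $m$ is Radon.

For $j\ge0$ let $\lambda^{j}$ be the counting measure on the points $(x,2^{-j}w)$, where $(x,x+w)$ ranges over the bounded components of $\R\setminus Q$. Any two of these points, for the same or for different values of $j$, are at hyperbolic distance at least $\log2$. Hence $\sum_{j}\|\lambda^{j}\|<\infty$. All the terms of this sum are equal, so they vanish. Thus $Q$ is a.e. a nondegenerate interval. Now let $\lambda$ be hyperbolic area on $Q\times(0,\infty)$, so that $0<\|\lambda\|<\infty$. The map $(x,y)\mapsto(x,2y)$ pushes $\lambda$ to $2\lambda$, which is a contradiction. $\square$

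\begin{lem}
\label{Lspeed}We have $\ell>0$.
\end{lem}

\emph{Proof:} We use the entropy argument behind the invariance principle of \cite{Le}. Let $\Theta$ be a uniform point of $\Sp$ which is independent of $(v,a)$, and let $X_{n}\in\Sp$ be its image under $g_{n}^{-1}$. The Jacobian of $g$ on $\Sp$ is at most $\|g\|^{2}$. So by stationarity and the chain rule for mutual information,
\[
\sum_{j=1}^{n}I(X_{j};a_{1}\mid v)=I(X_{n};a_{1},\ldots,a_{n}\mid v)\le2\int\log\|g_{n}\|\,d\nu.
\]
Let $\eta_{v}^{j}$ be the law of $X_{j}$ given $v$. Its law given $v$ and $a_{1}=\gamma$ is $\gamma^{-1}\eta_{\gamma v}^{j-1}$. If $\ell=0$, then Pinsker's inequality gives, in total variation,
\[
\frac{1}{n}\sum_{j=1}^{n}\int\|\gamma^{-1}\eta_{\gamma v}^{j-1}-\eta_{v}^{j}\|\,d\mu(v)\longrightarrow0\quad\mbox{for each }\gamma\in\Sigma.
\]
A weak-$*$ limit point of $\frac{1}{n}\sum_{j\le n}\eta^{j}$, in the dual of $L^{1}(\mu;C(\Sp))$, is then an equivariant family. This contradicts Lemma \ref{Leq}. $\square$

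\medskip

Call $a\in\Sigma^{\mathbb{N}}$ \emph{regular} if $\xi_{g_{n}}$ converges to a point $\xi=\xi(a)$ and
\begin{equation}
\tfrac{1}{n}\log\|g_{n}\|\rightarrow\ell,\qquad\tfrac{1}{n}\log|g_{n}\xi|\rightarrow-\ell.\label{E6}
\end{equation}
By the theorem of Oseledets this holds $\nu$-a.e. For regular $a$ we have $\xi(a)\in\Lambda$, and by (\ref{E1})
\begin{equation}
|g_{n}x|/\|g_{n}\|\rightarrow|\ip{x}{\xi(a)}|\quad\mbox{uniformly for }|x|=1.\label{E7}
\end{equation}
By recurrence $|g_{n}v|$ is a.s. bounded along a subsequence, so a.s. $\xi(a)\in C_{v}$. Thus
\[
Z'=\{(v,a)\in Z\::\:a\mbox{ is regular and }\xi(a)\in C_{v}\}
\]
has full measure. For $z=(v,a)\in Z'$ we write $\xi(z)=\xi(a)$ and $r(z)=|a_{1}\xi(z)|$, so that $a_{1}\xi(z)=r(z)\xi(Tz)$. Let $\omega_{v}$ be the law of $\xi(a)$ under $\PP_{v}$.

\begin{lem}
\label{Lnc}For $\mu$-a.e. $v$ the measure $\omega_{v}$ has no atoms. Moreover there is $A(v)<\infty$ such that for every $A\ge A(v)$, and every unit vector $x$ with $|\ip{x}{v}|\le1/A$,
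\[
\PP_{v}\{a\mbox{ is regular and }|g_{n}x|\ge\|g_{n}\|/A\mbox{ for all }n\ge0\}\ge0.99.
\]
\end{lem}

\emph{Proof:} We have $\omega_{v}=\sum_{\gamma}p(v,\gamma)\gamma^{-1}\omega_{\gamma v}$. So the largest mass $\alpha(v)$ of an atom of $\omega_{v}$ satisfies $\alpha(v)\le\sum_{\gamma}p(v,\gamma)\alpha(\gamma v)$. By stationarity and ergodicity $\alpha$ is a.e. constant. If it is positive, then the finite sets of atoms of mass $\alpha$ form an equivariant family, contrary to Lemma \ref{Leq}.

The unit vectors $x$ with $|\ip{x}{v}|\le1/(2|v|)$ form a compact set which contains no multiple of $v$. For each of them $\ip{x}{\cdot}$ vanishes at no more than two points of $C_{v}$. By compactness there is $c>0$ with $\omega_{v}\{|\ip{x}{\xi}|\le c\}\le0.005$ for all these $x$. The second claim now follows from (\ref{E7}) and Egorov's theorem, together with the bound $|g_{n}x|\ge e^{-2Ln}\|g_{n}\|$ for small $n$. $\square$

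\medskip

For $z=(v,a)\in Z'$ and $t\in\R$ set
\[
z^{t}=(v+t\xi(z),a)\in Z'.
\]
The circles $v+t\xi(z)$ form the pencil of circles tangent to $C_{v}$ at $\xi(z)$. The partition of $Z'$ into the lines $\{z^{t}:t\in\R\}$ has a Borel cross-section, given by the point where $|v|$ is least. So $\nu$ disintegrates into probability measures on these lines, and we fix a Borel version defined on every line. Let $\nu_{z}$ be the measure on the line through $z$, written in the coordinate $t$. Define
\[
J_{z}(t)=\prod_{n\ge1}\frac{p(g_{n}(v+t\xi),a_{n}^{-1})}{p(g_{n}v,a_{n}^{-1})}\quad\mbox{and}\quad B(z)=\sum_{n\ge0}|g_{n}\xi|,\quad\mbox{where }\xi=\xi(z).
\]
By (\ref{E3}) and (\ref{E6}) we have $B(z)<\infty$, the product converges, and $\log J_{z}$ is Lipschitz with constant $C_{0}B(z)$.

Let $\sigma_{z}$ be the multiple of $J_{z}^{-1}\nu_{z}$ with $\int e^{-t^{2}}d\sigma_{z}=1$. We give the space of Radon measures on $\R$ the vague topology, write $\sigma\sim\sigma'$ when two measures are proportional, and denote by $r_{*}\sigma$ the image of $\sigma$ under $t\mapsto rt$.

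\begin{lem}
\label{Lcond}(i) For every $z\in Z'$ and $t\in\R$ we have $\sigma_{z^{t}}\sim\sigma_{z}(\cdot+t)$.

(ii) There is a Borel set $Z''\subset Z'$ of full measure, with $T^{-1}Z''=Z''$, such that
\[
\sigma_{T^{n}z}\sim|g_{n}\xi(z)|_{*}\,\sigma_{z}\quad\mbox{for every }z\in Z''\mbox{ and }n\ge0.
\]
\end{lem}

\emph{Proof:} Part (i) follows from $\nu_{z^{t}}=\nu_{z}(\cdot+t)$ and $J_{z^{t}}=J_{z}(\cdot+t)/J_{z}(t)$.

On the set $\{a_{1}=\gamma\}$ the map $T$ is injective, and by (\ref{E5}) it carries $\nu$ to $p(\cdot,\gamma^{-1})\nu$. It also carries lines onto lines, since $T(z^{t})=(Tz)^{r(z)t}$. By uniqueness of disintegration, for a.e. $z$
\[
\nu_{z}\sim p(a_{1}(v+t\xi),a_{1}^{-1})\cdot(1/r(z))_{*}\nu_{Tz}.
\]
On the other hand $J_{z}(t)$ is a constant multiple of $p(a_{1}(v+t\xi),a_{1}^{-1})J_{Tz}(r(z)t)$. Dividing gives $\sigma_{Tz}\sim r(z)_{*}\sigma_{z}$. Since $T$ and its inverse branches preserve null sets, we may remove the grand orbits of the exceptional points and iterate. $\square$

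\medskip

The last lemma is a maximal inequality. It says that we can apply $T$ any number of times, return to the original scale along a random branch of $T^{-1}$, and still expect to land in a given large set. For a Borel set $K\subset Z'$, $z\in Z'$ and $s\in\R$, let $q_{K}(z,s)$ be the probability that the preimage chain from $z$ has a time $j\ge0$ with
\begin{equation}
z_{(j)}\notin K\quad\mbox{and}\quad s+\log|k_{j}\xi(z)|\in[-1,L+1].\label{E8}
\end{equation}
Set
\[
K^{*}=\{z\in Z'\::\:q_{K}(T^{n}z,\log|g_{n}\xi(z)|)\le0.01\mbox{ for all }n\ge0\}.
\]

\begin{lem}
\label{Lmax}As $\nu(K)$ tends to $1$, so does $\nu(K^{*})$.
\end{lem}

\emph{Proof:} The map $\tilde{T}(z,s)=(Tz,s+\log r(z))$ preserves $\tilde{\nu}=\nu\times ds$. Its preimage chain is $(z_{(j)},s+\log|k_{j}\xi(z)|)$. Set $W=(Z'\setminus K)\times[-2,L+2]$, and let $D$ be the set of points from which this chain visits $W$ with probability greater than $0.01$. For $R>0$ set $D_{R}=D\cap\{s\ge-R\}$, and let $D_{R}^{0}$ be the set of points of $D_{R}$ whose $\tilde{T}$-orbit never returns to $D_{R}$.

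By (\ref{E6}) the second coordinate tends to $-\infty$ along every $\tilde{T}$-orbit. Hence the sets $\tilde{T}^{-j}D_{R}^{0}$, $j\ge0$, partition the set $O_{R}$ of points whose orbit meets $D_{R}$. So by (\ref{E5}), for every Borel set $V$,
\begin{equation}
\tilde{\nu}(V\cap O_{R})=\int_{D_{R}^{0}}\mathbb{E}(\mbox{number of visits of the chain to }V)\,d\tilde{\nu}.\label{E9}
\end{equation}
Taking $V=W$ gives $\tilde{\nu}(D_{R}^{0})\le100(L+4)(1-\nu(K))$.

Let $K_{0}$ be the set of $z$ with $|g_{n}\xi(z)|<e^{-2}$ for all $n\ge n_{0}$. Its measure is close to $1$ when $n_{0}$ is large. Two visits of the chain to $K_{0}\times[-1,1]$ are less than $n_{0}$ steps apart, so by (\ref{E9})
\[
\tilde{\nu}((K_{0}\times[-1,1])\cap O_{R})\le100n_{0}(L+4)(1-\nu(K)).
\]
If $z\notin K^{*}$ and $|s|\le1$, then the orbit of $(z,s)$ meets $D$. Letting $R\to\infty$ we find that $2\nu(K_{0}\setminus K^{*})$ satisfies the same bound. Since $K_{0}$ does not depend on $K$, the lemma follows. $\square$

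\subsection{Identification of the conditional measures}

\begin{thm}
\label{T2}For $\nu$-a.e. $z$ the measure $\nu_{z}$ is proportional to $J_{z}(t)\,dt$.
\end{thm}

\emph{Proof:} Set $\Per(z)=\{t\in\R:\sigma_{z}(\cdot+t)\sim\sigma_{z}\}$. This is a closed subgroup of $\R$, and $\Per(Tz)=r(z)\Per(z)$ by Lemma \ref{Lcond}. By ergodicity it is a.e. trivial, a.e. of the form $t_{0}(z)\mathbb{Z}$ with $t_{0}(z)>0$, or a.e. equal to $\R$. In the second case $t_{0}(T^{n}z)=|g_{n}\xi|t_{0}(z)\to0$, contrary to Poincar\'e recurrence. In the third case $\sigma_{z}\sim e^{\kappa(z)t}dt$ with $\kappa(T^{n}z)=\kappa(z)/|g_{n}\xi|$. Recurrence then gives $\kappa=0$ a.e., which is the claim. So we assume that $\Per(z)=\{0\}$ a.e., and derive a contradiction.

\smallskip

\emph{Step 1: The good sets.} Set $\epsilon=\ell/(200L)$. By Lusin's theorem and Lemmas \ref{Lnc} and \ref{Lmax}, there are a compact set $K\subset Z''$ and constants $A_{1},B_{1}$ with the following properties. On $K$ the maps $\xi(z)$ and $\sigma_{z}$ are continuous, $\Per(z)=\{0\}$, and $B(z)\le B_{1}$. Also, the set
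\[
K_{1}=\{(v,a)\in K\cap K^{*}\::\:A(v)\le A_{1}\}
\]
has measure greater than $1-\epsilon$. Define $\eta>0$ by $C_{0}A_{1}B_{1}e^{4L}\eta=0.1$.

By Egorov's theorem there is $K_{2}\subset Z''$, with $\nu(K_{2})>0.99$, on which the limits (\ref{E6}) and the Birkhoff averages of $1_{K_{1}}$ converge uniformly. For large $A_{2}$ the set
\[
Y=\{v\::\:\PP_{v}\{a:(v,a)\in K_{2}\}\ge0.9\mbox{ and }A(v)\le A_{2}\}
\]
has positive measure. Since $m$ has no atoms, $Y$ contains distinct points $v,v'$ which are arbitrarily close. Write $w=v'-v$ and $|w|=e^{-\ell R}$. In what follows, limits and the symbol $o(R)$ refer to a sequence of such pairs with $R\to\infty$.

\smallskip

\emph{Step 2: Two paths with a long common beginning.} Set $N_{1}=\lfloor0.9R\rfloor$. Let $\mathcal{A}$ be the set of words of length $N_{1}$ which extend to some $a$ with
\begin{equation}
(v,a)\in K_{2}\quad\mbox{and}\quad|g_{j}w|\ge\|g_{j}\||w|/A_{2}\mbox{ for all }j\ge0.\label{E10}
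\end{equation}
Since $v,v'\in\C$ we have $|\ip{w}{v}|\le|w|^{2}/2$. So Lemma \ref{Lnc} applies to $w/|w|$, and $\PP_{v}(\mathcal{A})\ge0.89$. For a word in $\mathcal{A}$ we have $\sum_{j\le N_{1}}|g_{j}w|\le e^{-0.1\ell R+o(R)}$. By (\ref{E3}) it follows that $\PP_{v'}(\mathcal{A})\ge0.8$ for large $R$. Since $v'\in Y$, there are $z=(v,a)$ satisfying (\ref{E10}) and $z'=(v',a')\in K_{2}$, such that $a$ and $a'$ have the same first $N_{1}$ letters.

For $j\le N_{1}$ set
\[
\xi_{j}=\xi(T^{j}z),\quad\xi_{j}'=\xi(T^{j}z'),\quad b(j)=\log|g_{j}\xi(z)|,\quad b'(j)=\log|g_{j}\xi(z')|.
\]
Both $b(j)$ and $b'(j)$ equal $-\ell j+o(R)$. By (\ref{E2}) the quantity $|\xi_{j}-\xi_{j}'|^{2}e^{b(j)+b'(j)}$ does not depend on $j$. Comparing with $j=N_{1}$ gives
\begin{equation}
|\xi_{j}-\xi_{j}'|\le e^{-0.2\ell R+o(R)}\quad\mbox{for }j\le0.7R.\label{E11}
\end{equation}

\smallskip

\emph{Step 3: Two good times.} Call $j\le N_{1}$ good if $T^{j}z$ and $T^{j}z'$ both lie in $K_{1}$. For large $R$ at most $2\epsilon R$ times are not good. Set $e(j)=\log|g_{j}w|-b(j)$, so that $e(j)=\ell(2j-R)+o(R)$ by (\ref{E10}). The increments of $b$ are at most $L$ in absolute value, and those of $e$ are at most $2L$. Hence for each $\tau\in[0.25\ell R,0.35\ell R]$ there are integers $n\in[0.2R,0.4R]$ and $N\in[0.6R,0.7R]$ with
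\[
|b(n)+\tau|\le L\quad\mbox{and}\quad|e(N)-\log\eta-\tau|\le2L.
\]
The set of $\tau$ for which one of these inequalities holds at a time that is not good has measure at most $12\epsilon LR<0.1\ell R$. So we can choose $n$ and $N$ to be good, and then $|e(N)+b(n)-\log\eta|\le3L$.

Set
\[
y=T^{n}z,\quad y'=T^{n}z',\quad u=T^{N}z,\quad u'=T^{N}z',\quad\bar{w}=g_{N}w,
\]
and also $s=b(N)-b(n)$ and $s'=b'(N)-b'(n)$. Then $s\to-\infty$ and
\begin{equation}
\eta e^{-3L}\le e^{-s}|\bar{w}|\le\eta e^{3L}.\label{E12}
\end{equation}
Since $b(j+1)-b(j)=\log|a_{j+1}\xi_{j}|$, and similarly for $b'$, it follows from (\ref{E11}) that $s-s'\to0$. The distance between $y$ and $y'$ in $Z$ tends to $0$ as well. Finally, since $y,y'\in K^{*}$,
\begin{equation}
q_{K}(u,s)\le0.01\quad\mbox{and}\quad q_{K}(u',s')\le0.01.\label{E13}
\end{equation}

\smallskip

\emph{Step 4: Returning along another branch.} Run the preimage chain from $u$. Since $u\in K_{1}$ and $|\ip{\bar{w}}{g_{N}v}|\le|\bar{w}|^{2}/2$, Lemma \ref{Lnc} applies to both $\xi_{N}$ and $\bar{w}/|\bar{w}|$. So with probability at least $0.98$ we have $\|k_{i}\|\to\infty$ and
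\begin{equation}
|k_{i}\xi_{N}|\ge\|k_{i}\|/A_{1},\qquad|k_{i}\bar{w}|\ge\|k_{i}\||\bar{w}|/A_{1}\quad\mbox{for all }i\ge0.\label{E14}
\end{equation}
On this event stop at the first time $j$ at which $\theta=e^{s}|k_{j}\xi_{N}|$ is at least $1$, so that $1\le\theta\le e^{L}$. By (\ref{E13}), with probability at least $0.97$ we have in addition that $x=u_{(j)}$ lies in $K$. Let $\mathcal{B}$ be the set of the stopped words obtained in this way. None of them is a prefix of another.

For a word in $\mathcal{B}$ we have $\sum_{i\le j}|k_{i}\xi_{N}|\le B(x)|k_{j}\xi_{N}|\le B_{1}e^{L-s}$. So by (\ref{E12}) and (\ref{E14}),
\begin{equation}
\sum_{i\le j}|k_{i}\bar{w}|\le A_{1}|\bar{w}|\sum_{i\le j}|k_{i}\xi_{N}|\le A_{1}B_{1}e^{4L}\eta\quad\mbox{and}\quad|k_{j}\bar{w}|\ge\frac{\eta e^{-3L}}{A_{1}}.\label{E15}
\end{equation}
By (\ref{E3}) and the choice of $\eta$, the preimage chain from $u'$ follows a word of $\mathcal{B}$ with probability at least $0.97e^{-0.1}$. For such a word set $\theta'=e^{s'}|k_{j}\xi_{N}'|$. From (\ref{E11}), (\ref{E14}) and $s-s'\to0$ we get $\theta'/\theta\to1$, uniformly over $\mathcal{B}$. In particular $\log\theta'\in[-1,L+1]$ for large $R$. By (\ref{E13}) there is therefore a word in $\mathcal{B}$ for which $x'=u'_{(j)}$ also lies in $K$. Fix such a word. By Lemma \ref{Lcond}(ii),
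\begin{equation}
\sigma_{x}\sim\theta_{*}\sigma_{y}\quad\mbox{and}\quad\sigma_{x'}\sim\theta'_{*}\sigma_{y'}.\label{E16}
\end{equation}

\smallskip

\emph{Step 5: Passing to the limit.} Along a subsequence $x\to x_{\infty}$ and $x'\to x_{\infty}'$ in $K$, the points $y,y'$ have a common limit in $K$, and $\theta,\theta'$ have a common limit in $[1,e^{L}]$. From (\ref{E16}) and the continuity of $\sigma$ on $K$ we get $\sigma_{x_{\infty}}\sim\sigma_{x_{\infty}'}$.

The points $x$ and $x'$ share at least $N_{1}-N$ initial letters, so $x_{\infty}$ and $x_{\infty}'$ have the same second coordinate. The first coordinates of $x$ and $x'$ differ by $k_{j}\bar{w}$, whose norm is bounded away from $0$ and $\infty$ by (\ref{E15}). Since $\|k_{j}\|\ge e^{-s}\to\infty$, it follows from (\ref{E1}) and (\ref{E14}) that the angle between the lines $\R k_{j}\bar{w}$ and $\R k_{j}\xi_{N}=\R\xi(x)$ tends to $0$. As $\xi$ is continuous on $K$, we conclude that $x_{\infty}'=(x_{\infty})^{t}$ for some $t\ne0$. By Lemma \ref{Lcond}(i) this gives $t\in\Per(x_{\infty})$, which contradicts $x_{\infty}\in K$. $\square$

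\section{\label{S4}Proofs of Theorem \ref{T1} and its corollaries}

\subsection{\label{S4.1}Preliminaries}

We shall use three known results. The first is due to De Philippis and Rindler \cite[Corollary 1.12]{DR}.

\begin{thm}
\label{TDR}Let $\lambda$ be a finite measure on $\R^{3}$, and let $X_{1},X_{2},X_{3}$ be bounded Borel vector fields with compact support. Assume that the distributional divergence of each $X_{i}\lambda$ is a finite measure. Then the restriction of $\lambda$ to the set where $X_{1},X_{2},X_{3}$ are linearly independent is absolutely continuous.
\end{thm}

The second is due to Sullivan \cite{Su}. The Patterson--Sullivan measure $\rho$ on $\Lambda$ satisfies $\rho(B(\xi,r))\asymp r^{\delta}$ for $\xi\in\Lambda$ and $0<r<1$. In particular $0<\mathcal{H}^{\delta}(\Lambda)<\infty$.

For $\xi\in\Sp$ the function $v\mapsto\ip{v}{\xi}$ has no critical points on $\C$. So as $r\downarrow0$, the restrictions of $(2r)^{-1}\LL$ to $\{|\ip{v}{\xi}|\le r\}$ converge to a smooth positive measure $\LL_{\xi}$ on the circles through $\xi$. Set $\beta=\int\LL_{\xi}\,d\rho(\xi)$. The third result is the following.

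\begin{thm}
\label{TMO}If $\delta>1$, then every $\Gamma$-invariant Borel subset of $\C$ is $\beta$-null or $\beta$-conull.
\end{thm}

Indeed, Mohammadi and Oh \cite{MO1} prove that for convex cocompact $\Gamma$ with $\delta>1$, a one-parameter unipotent group $U<H$ acts ergodically on $\Gamma\backslash G$ with respect to the Burger--Roblin measure. The lift of that measure to $G$ has the following measure class: the image under $g$ of the fixed point of $U$ is distributed according to $\rho$, and given this point the distribution of $g$ is smooth. Its projection to $G/H$ therefore has the same null sets as $\beta$. Since an $H$-invariant set is $U$-invariant, Theorem \ref{TMO} follows.

\subsection{Auxiliary lemmas}

In the next two lemmas $m$ is as in section \ref{S3}.

\begin{lem}
\label{Lac}There is an invariant Borel set $E\subset\C_{3}$ such that $m$ is a multiple of $\LL|_{E}$.
\end{lem}

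\emph{Proof:} Let $\chi$ be a smooth function with compact support in a chart of $\C$, let $O\subset\Sp$ be a ball, and let $B_{0}>0$. Let $W$ be the set of $z\in Z'$ with $\xi(z)\in O$ and $B(z)\le B_{0}$, which is a union of lines. Define a vector field tangent to $\C$ by
\[
X(v)=\chi(v)\int1_{W}(v,a)\,\xi(a)\,d\PP_{v}(a).
\]
For a smooth function $f$ on $\C$,
\[
\int df(X)\,d\mu=\int_{W}\int\chi(v+t\xi)\,\frac{d}{dt}f(v+t\xi)\,d\nu_{z}(t)\,d\nu(z).
\]
By Theorem \ref{T2}, for a.e. $z\in W$ the logarithm of the density of $\nu_{z}$ is Lipschitz with constant $C_{0}B_{0}$. Integrating by parts in $t$, we see that the right hand side is $O(\sup|f|)$. Hence the divergence of $X\mu$ is a finite measure.

By Lemma \ref{Lnc}, for a.e. $v$ the support of $\omega_{v}$ contains three distinct points of $C_{v}$, and these span the tangent space $v^{\perp}$. Small balls around the three points, a large $B_{0}$, and a function $\chi$ with $\chi(v)\ne0$ give three fields which are independent at $v$. Countably many such triples suffice for a.e. $v$, so $m\ll\LL$ by Theorem \ref{TDR}. The density $dm/d\LL$ is an invariant function, and so it is $m$-a.e. constant. $\square$

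\begin{lem}
\label{Lbr}We have $\delta>1$, $\beta\ll\LL$ and $\beta(\C\setminus E)=0$.
\end{lem}

\emph{Proof:} For a compact set $Y\subset\C$, distinct $\xi,\xi'\in\Sp$ and $r>0$,
\begin{equation}
\begin{gathered}
\LL\{v\in Y:|\ip{v}{\xi}|\le r\}=O(r),\\
\LL\{v\in Y:|\ip{v}{\xi}|\le r,\ |\ip{v}{\xi'}|\le r\}=O\bigl(r^{2}/|\xi-\xi'|\bigr).
\end{gathered}\label{E17}
\end{equation}
To see this write $v=(v_{0},(1+v_{0}^{2})^{1/2}\mathbf{n})$, where $\mathbf{n}$ is a unit vector in $\R^{3}$. For fixed $\mathbf{n}$, the derivative of $\ip{v}{\xi}$ in $v_{0}$ is negative, and is bounded away from $0$ for bounded $v_{0}$. This gives the first bound. The inequality $|\ip{v}{\xi-\xi'}|\le2r$ confines $\mathbf{n}$ to a set of area $O(r/|\xi-\xi'|)$, which gives the second.

Cover $\Lambda$ by $O(r^{-\delta})$ balls of radius $r$. By (\ref{E17}), the number of these balls which meet $C_{v}$ has integral $O(r^{1-\delta})$ over $Y$. For a.e. $v\in E$ this number tends to infinity as $r\downarrow0$, since $C_{v}\cap\Lambda$ carries the non-atomic measure $\omega_{v}$. So $\delta>1$ by Fatou's lemma.

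Set $f_{r}(v)=(2r)^{-1}\rho\{\xi':|\ip{v}{\xi'}|\le r\}$, so that $f_{r}\LL\to\beta$ vaguely. As in Kaufman's proof of the projection theorem (see \cite[Chapter 9]{Ma}), (\ref{E17}) gives
\[
\int_{Y}f_{r}^{2}\,d\LL\le\mathrm{const}\cdot\iint\frac{d\rho(\xi)\,d\rho(\xi')}{|\xi-\xi'|}<\infty.
\]
Hence $\beta=f\LL$, where $f$ is the weak limit of $f_{r}$ in $L_{loc}^{2}(\LL)$.

Let $\chi\ge0$ be continuous with compact support. By Lemma \ref{Lac} we have $\mu=c\pi1_{E}\LL$ for some $c>0$, and so
\begin{equation}
\lim_{r\downarrow0}\int\chi f_{r}\,d\mu=c\int_{E}\chi\pi\,d\beta.\label{E18}
\end{equation}
On the other hand, with $\xi=\xi(z)$,
\[
\int\chi f_{r}\,d\mu=\iint\Bigl(\frac{1}{2r}\int_{\{t\,:\,|\ip{v+t\xi}{\xi'}|\le r\}}\chi(v+t\xi)\,d\nu_{z}(t)\Bigr)\,d\rho(\xi')\,d\nu(z).
\]
If $\xi'\ne\xi$ then $\ip{\xi}{\xi'}\ne0$, so exactly one circle of the pencil passes through $\xi'$. By Theorem \ref{T2} the density of $\nu_{z}$ is continuous and positive. Hence the expression in parentheses has a positive limit whenever $\chi$ is positive at that circle. If $\chi$ is positive on a large enough set, Fatou's lemma shows that the limit in (\ref{E18}) is positive. So $\beta(E)>0$, and $E$ is $\beta$-conull by Theorem \ref{TMO}. $\square$

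\begin{lem}
\label{Lat}Let $v\in\C_{3}$ be an atom of an invariant Radon measure. Then $\Gamma v$ is closed and discrete, and the stabilizer $\Gamma_{v}$ is non-elementary. There are only countably many such $v$.
\end{lem}

\emph{Proof:} The orbit $\Gamma v$ meets every compact set in finitely many points. Hence for each $D>0$, the elements $\gamma$ with $d(\gamma o,P_{v})\le D$ lie in finitely many cosets $\Gamma_{v}\gamma$. The convex hull of $C_{v}\cap\Lambda$ lies in $P_{v}$ and within bounded distance of $\Gamma o$, so it lies within bounded distance of $\Gamma_{v}o$. Thus the limit set of $\Gamma_{v}$ is $C_{v}\cap\Lambda$, which has at least three points. It follows that $\Gamma_{v}$ is non-elementary, and that $C_{v}$ passes through three fixed points of nontrivial elements of $\Gamma$. There are only countably many such triples. $\square$

\subsection{Proofs of the main results}

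Let $m'$ be any invariant Radon measure carried by $\C_{3}$. By (\ref{E4}) the quasi-invariant measure $\pi m'$ is finite. Taking its ergodic decomposition and dividing by $\pi$, we can write $m'$ as an integral of ergodic invariant Radon measures carried by $\C_{3}$.

\medskip

\emph{Proof of Theorem \ref{T1}:} An ergodic measure with an atom is carried by a single orbit, and is described by Lemma \ref{Lat}. If $m$ is ergodic and non-atomic, then by Lemmas \ref{Lac} and \ref{Lbr} we have $\delta>1$, and $m$ is a multiple of $\LL|_{E}$ for a $\beta$-conull set $E$. Since $0\ne\beta\ll\LL$, two such measures are not mutually singular, and so they are proportional.

Assume $\LL(\C_{3})>0$. By Lemma \ref{Lat}, the atomic ergodic components of $\LL|_{\C_{3}}$ are all carried by one countable set, which is $\LL$-null. So almost all the components are non-atomic, and hence are proportional to each other. It follows that $\delta>1$, that $\LL|_{\C_{3}}$ is ergodic, and that up to scaling it is the only non-atomic ergodic measure. If $\LL(\C_{3})=0$, then by Lemma \ref{Lac} there is no such measure. This proves (i).

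To complete the proof of (ii), assume $\delta>1$. We use Marstrand's slicing theorem (see Theorems 7.7 and 10.10 in \cite{Ma}): a planar Borel set of positive and finite $\mathcal{H}^{\delta}$ measure meets almost every line in dimension at most $\delta-1$, with equality for a set of lines of positive measure. Apply it to the bounded parts of $\Lambda$, after sending a point of $\Sp$ to infinity, and integrate over that point. This gives
\begin{equation}
\LL\{v\in\C\::\:\dim_{H}(C_{v}\cap\Lambda)=\delta-1\}>0,\label{E19}
\end{equation}
and in particular $\LL(\C_{3})>0$. $\square$

\medskip

\emph{Proof of Corollary \ref{C1}:} Apply Theorem \ref{T1} and Lemma \ref{Lat} to the ergodic components. $\square$

\medskip

\emph{Proof of Corollary \ref{C2}:} If $\delta\le1$ then $\LL(\C_{3})=0$. If $\delta>1$, then the set in (\ref{E19}) is an invariant subset of $\C_{3}$ of positive measure, so by ergodicity it has full measure in $\C_{3}$. $\square$

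\medskip

\emph{Proof of Corollary \ref{C3}:} Since $\Gamma$ and $H$ are unimodular, the $H$-invariant Radon measures on $\Gamma\backslash G$ correspond to the $\Gamma$-invariant Radon measures on $G/H$. This correspondence preserves ergodicity and closed orbits, and takes the Haar measure to $\LL$.

The set $F^{*}$ corresponds to the set $\C^{*}$ of circles which have points of $\Lambda$ on both sides. A Sierpi\'nski carpet stays connected when two points are removed, so $\C^{*}\subset\C_{3}$. Since $\C^{*}$ is open, invariant and nonempty, part (ii) of Theorem \ref{T1} gives $\LL|_{\C_{3}}=\LL|_{\C^{*}}$. An ergodic measure which charges $\C^{*}$ is carried by it, so the corollary follows from part (i). $\square$

\end{document}
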